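\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\Om}{\Omega}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
\newcommand{\sR}{\mathsf R}
\newcommand{\fp}{\mathfrak p}

\begin{document}
\title{Generic global well-posedness of the 2D nonhomogeneous incompressible nematic liquid crystal flows with swirl and vacuum}
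\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional nonhomogeneous incompressible nematic liquid crystal flows on $\R^2$ in the class of rotationally equivariant solutions, in which the fluid may swirl and the director may twist. Such solutions can blow up in finite time. We prove that blow-up is exceptional: for every bounded radial density, vacuum allowed, the data that generate a global strong solution form a dense $G_\delta$ set. No smallness and no geometric condition on the director are imposed. When the density is bounded away from zero, we also show that for any fixed equivariant data, blow-up is prevented by stirring the fluid arbitrarily weakly for an arbitrarily short time.
\end{abstract}

\section{Introduction}

Nematic liquid crystals flow like ordinary liquids, but their rod-like molecules keep a common mean direction. The continuum theory of this phase is due to Ericksen \cite{Er} and Leslie \cite{Le}, and Lin \cite{Lin} proposed a simplified model. Its version with variable density in the plane is
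\begin{equation}\label{sys}
\begin{cases}
\varrho_t+\operatorname{div}(\varrho u)=0,\\
\varrho u_t+\varrho u\cdot\nabla u-\Delta u+\nabla P=-\operatorname{div}(\nabla d\odot\nabla d),\\
d_t+u\cdot\nabla d=\Delta d+|\nabla d|^2d,\\
\operatorname{div}u=0,\qquad |d|=1,
\end{cases}
\end{equation}
with data $(\varrho,\varrho u,d)|_{t=0}=(\varrho_0,\varrho_0u_0,d_0)$. The unknowns are the density $\varrho\ge0$, the velocity $u$, the pressure $P$ and the director $d\in\mathbb S^2$, and $(\nabla d\odot\nabla d)_{ik}=\partial_id\cdot\partial_kd$. The material constants are normalized to one.

For constant density, Lin--Lin--Wang \cite{LLW} and Hong \cite{Hong} constructed global weak solutions with finitely many singular times. Lei--Li--Zhang \cite{LLZ} gave a direct proof that there are no singularities under the geometric condition
\begin{equation}\label{geo}
\inf d_{03}>0 .
\end{equation}
For variable density, Li \cite{Li} obtained global strong solutions under \eqref{geo} away from vacuum, and Liu--Liu--Tan--Zhong \cite{LLTZ} did so for large data with vacuum. See \cite{LiLZ} for small energy and \cite{LeiW} for density-dependent viscosity. The authors of \cite{LLTZ} raise the problem of global strong solvability for large data without \eqref{geo}.

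Some restriction is necessary. Every corotational harmonic map heat flow solves \eqref{sys} with $u=0$ and any radial density, and such flows can blow up, as Chang--Ding--Ye \cite{CDY} discovered. Rapha\"el--Schweyer \cite{RS} showed that blow-up can be stable within the corotational class. Lai--Lin--Wang--Wei--Zhou \cite{LLWWZ} constructed singularities of the coupled system with constant density. The remaining question is whether singularities are typical. For the heat flow, van den Berg--Williams \cite{BW} gave formal and numerical evidence that blow-up is unstable once the director is free to twist, and the same was conjectured in \cite{MRR,RS}. D\'avila--del Pino--Wei \cite{DPW} proved that their singular solutions persist along a hypersurface of data. For the coupled system, Chen--Wang--Wei--Yang \cite{CWWY} showed that a Couette flow suppresses blow-up for a class of data. We know of no earlier result showing that a singularity of \eqref{sys} can be removed by an arbitrarily small perturbation.

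We answer the question in the rotationally equivariant class. Let $(r,\varphi)$ be polar coordinates and $\sR v=e_3\times v$. We consider solutions of the form
\begin{equation}\label{ans}
\varrho=\varrho_0(r),\qquad u=\Om(r,t)\,x^\perp,\qquad d=e^{\varphi\sR}v(r,t),\quad v\in\mathbb S^2 .
\end{equation}
Such solutions are genuinely coupled: a twist of the director drives the swirl, and the swirl twists the director. (See \cite{CY} for equivariant solutions that concentrate in infinite time.) Fix a radial $\varrho_0\in L^\infty(\R^2)$ with $\varrho_0\ge0$, and a pole $e_\infty=\pm e_3$. Let $\mathcal X$ be the set of pairs $(u_0,d_0)$ of the form \eqref{ans} with
\[
\sqrt{\varrho_0}\,u_0\in L^2(\R^2),\qquad \nabla u_0\in L^2(\R^2),\qquad d_0-e_\infty\in H^2(\R^2).
\]
These norms make $\mathcal X$ a complete metric space.

\begin{definition}
A strong solution on $[0,T)$ is a solution of the form \eqref{ans} that satisfies \eqref{sys} almost everywhere, attains the data, and obeys
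\[
d-e_\infty\in C_tH^2\cap L^2_tH^3,\quad d_t\in L^2_tH^1,\quad \sqrt\varrho\,u,\ \nabla u\in C_tL^2,\quad \sqrt\varrho\,u_t,\ \nabla^2u\in L^2_tL^2
\]
on compact subintervals of $[0,T)$. We write $T^*$ for the maximal existence time.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $\varrho_0\in L^\infty(\R^2)$ be radial and nonnegative. For every $T<\infty$, the set of data with $T^*>T$ is open and dense in $\mathcal X$. Consequently \eqref{sys} has a unique global strong solution for all data in a dense $G_\delta$ subset of $\mathcal X$.
\end{theorem}

The fluid alone is enough to remove a singularity.

\begin{theorem}\label{stir}
Assume in addition that $\inf\varrho_0>0$. Fix any $(u_0,d_0)\in\mathcal X$ and any $0<t_1<T^*$. Add to the momentum equation a force $f(r,t)x^\perp/r$, where $f\in L^2(\R^2\times(0,t_1))$ and $f=0$ for $t>t_1$. Then the strong solution is global for all $f$ in a dense $G_\delta$ subset of a neighborhood of zero.
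\end{theorem}

\begin{remark}
The energy is arbitrary, $d_0$ may cover the sphere any number of times, and $\varrho_0$ may be discontinuous and may vanish on any radial set. No compatibility condition is required. The word ``generic'' cannot be dropped, since the blow-up data of \cite{RS} include maps that are constant outside a disk.
\end{remark}

\begin{remark}
The proof describes every singularity in the class \eqref{ans}. Exactly one bubble concentrates, and its scale is $(T^*-t)^{m+o(1)}$ for an integer $m\ge1$ (Lemmas \ref{one} and \ref{rate}). For the scalar corotational heat flow, bubble trees were excluded in \cite{Hout,Kim}, and these exponents were predicted in \cite{BHK} and realized in \cite{RS2}. We do not prove Theorem \ref{main} for data without symmetry.
\end{remark}

We comment on the proof. The swirl destroys the comparison and zero-number principles of the scalar equation. It is also not a small perturbation, because in the core of a rotating bubble the fluid turns at a rate comparable to that of the bubble. Moreover, a statement about generic data requires control of all singularities, including those that might form faster than any power of $T^*-t$.

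Our main tool is a nonlinear frequency function in the spirit of Poon \cite{Poon}. It compares the Gaussian mass of $1+d_3$ with the Gaussian antiholomorphic energy. The antiholomorphic derivative is a standard tool for harmonic map flows; see \cite{GNT,SW}. To include the fluid we split the swirl into two parts. The first is generated by the bubble, has an artificially shortened memory, and enters with a good sign. The second is subcritical. This gives sharp bounds on the bubble. We then show that variations of its complex scale parameter decay at most very slowly, while the parameter itself tends to zero. If an open set of data blew up, one could therefore wind the phase of the bubble too many times by a negligible change of the data.

Section 2 collects identities and elementary inequalities. Section 3 contains the local theory, Section 4 the estimates near a singular time, and Section 5 the proofs of the theorems. The letters $C$ and $c$ denote positive constants that may change from line to line, and $A\simeq B$ means $cA\le B\le CA$.

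\section{Preliminaries}

An integral with no differential is taken over $(0,\infty)$ with respect to $r\,dr$. We write $\|\cdot\|$ for the corresponding $L^2$ norm and $\|\cdot\|_R$ for the norm on $(0,R)$. The spaces $H^k$ and $L^4$ are those of $\R^2$. We fix a smooth nonincreasing $\chi_1$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$, and put $\chi_R=\chi_1(\cdot/R)$.

Let $w=v_1+\ii v_2$, $J=v\times{}$ and $\xi=e_3-v_3v$. Then $\sR v=-J\xi$ and $|\xi|^2=|w|^2=1-v_3^2$. Let $D$ denote covariant differentiation along $v$, and set
\[
q=v_r+\frac\xi r,\qquad B=D_r-\frac{v_3}r,\qquad B^*=-D_r-\frac{1+v_3}r,\qquad j=r\,v_r\cdot\sR v .
\]
The profile of $\Delta d+|\nabla d|^2d$ is $\tau=D_rv_r+v_r/r+v_3\xi/r^2$. Since $D\xi=-v_3\,dv$, we have
\begin{equation}\label{stat}
\tau=-B^*q,\quad B\xi=-v_3q,\quad |\nabla d|^2=|q|^2-\frac{2v_{3,r}}r,\quad j=-r\,q\cdot J\xi,\quad j_r=r\,\tau\cdot\sR v .
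\end{equation}
We also use the complex one-form $\vartheta=(1-v_3)\,dw+w\,dv_3$ on $\mathbb S^2$. It equals $(1-v_3)^2d\zeta$, where $\zeta=w/(1-v_3)$ is the stereographic coordinate. It satisfies $|\vartheta(X)|=(1-v_3)|X|$ and $|\nabla\vartheta|\le C|\xi|$.

\begin{lemma}
In the class \eqref{ans}, system \eqref{sys} is equivalent to
\begin{equation}\label{red}
v_t=\tau+\Om J\xi,\qquad \varrho r^3\Om_t=(r^3\Om_r-j)_r .
\end{equation}
For strong solutions, $\|\sqrt\varrho\,r\Om\|^2+\|\nabla d\|^2$ is nonincreasing, and $\|\tau\|^2+\|r\Om_r\|^2$ is integrable in time. Moreover,
\begin{align}
D_tq&=B\tau+\Om_rJ\xi-\Om v_3Jq,\label{qt}\\
j_t&=r(\tau\cdot\sR v)_r+2r\,v_r\cdot\sR\tau-r\Om_r|\xi|^2,\label{jt}\\
\vartheta(v_t)&=\partial_r[\vartheta(q)]+|q|^2w-\ii\Om(1-v_3)w .\label{vt}
\end{align}
For a smooth radial weight $\chi$,
\begin{align}
\frac12\frac d{dt}\int\chi|q|^2&=\frac12\int\chi_t|q|^2-\int\chi|\tau|^2-\int\chi_r\,q\cdot\tau+\int\chi\Om_r\,q\cdot J\xi,\label{wq}\\
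-\int\chi_r\,q\cdot\tau&=\frac12\int\Delta\chi\,|q|^2-\int\frac{\chi_r}r(1+v_3)|q|^2 .\label{wq2}
\end{align}
The moment $M_R=\int\chi_R(1-v_3)w\,dr$ satisfies
\begin{equation}\label{mom}
\dot M_R=-\int\chi_R'\,\vartheta(q)\,dr+\int\chi_R\,w\big(|q|^2-2\tau_3-\ii\Om(1-v_3)\big)\,dr .
\end{equation}
\end{lemma}

\begin{proof}
Up to a gradient, the elastic force is $-(\Delta d+|\nabla d|^2d)\cdot\nabla d$. Its radial part and the centrifugal force are gradients, and its angular part is $-j_r/r^2$. This gives \eqref{red} and the usual energy law. Identity \eqref{qt} follows from $D_tq=Bv_t$, and \eqref{jt} from $j_t=r(v_t\cdot\sR v)_r+2r\,v_r\cdot\sR v_t$.

For \eqref{vt}, note that $\vartheta(q)=(1-v_3)(w_r+w/r)+wv_{3,r}$ and
\[
\vartheta(\tau)=(1-v_3)\Big(w_{rr}+\frac{w_r}r-\frac w{r^2}\Big)+w\Big(v_{3,rr}+\frac{v_{3,r}}r\Big)+|\nabla d|^2w .
\]
By \eqref{stat}, $\vartheta(\tau)-\partial_r[\vartheta(q)]=|q|^2w$. Pairing \eqref{qt} with $\chi q$ gives \eqref{wq}, and \eqref{wq2} follows from $q\cdot\tau=\frac12\partial_r|q|^2+(1+v_3)|q|^2/r$. Finally, \eqref{mom} follows from \eqref{vt} and $d[(1-v_3)w]=\vartheta-2w\,dv_3$.
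\end{proof}

Hardy's inequality and \eqref{stat} give
\begin{equation}\label{hardy}
\|\Om\|+\sup_r|r\Om|\le C\|r\Om_r\|,\qquad \|j/r^2\|_R\le\|\tau\|_R\quad(0<R\le\infty).
\end{equation}
If $f$ is radial, $0\le\psi\le2$ and $\int\psi\le b\le\frac12$, then
\begin{equation}\label{log}
|f(r)|^2\le C\log(e+1/r)\|f\|_{H^1}^2,\qquad \int\psi\log(e+1/r)\le Cb\log(1/b).
\end{equation}
The second inequality follows by splitting the integral at $r=b$.

\begin{lemma}
Let $\chi\ge0$ be nonincreasing, and let $\psi$ be a tangent field along $v$ with $\psi$, $D_r\psi$ and $\psi/r$ in $L^2$. Then
\begin{equation}\label{coer}
\int\chi\Big(|D_r\psi|^2+\frac{1+v_3}{r^2}|\psi|^2\Big)\le\int\chi|B^*\psi|^2+\frac12\int\chi|q|^2|\psi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Expand the square, integrate by parts, and use $v_{3,r}=q_3-|\xi|^2/r$. This gives
\[
\int\chi|B^*\psi|^2=\int\chi\Big(|D_r\psi|^2+\Big(\frac{2(1+v_3)}{r^2}-\frac{q_3}r\Big)|\psi|^2\Big)-\int\frac{\chi_r}r(1+v_3)|\psi|^2 .
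\]
The last term is nonnegative, and $|q_3|/r\le|\xi||q|/r\le(1+v_3)/r^2+|q|^2/2$.
\end{proof}

If $d-e_\infty\in H^2$ and $v(0)=e_3$, then $q$ and its variations satisfy the hypotheses on $\psi$.

We next describe a single bubble. When $q=0$, the function $W=r\zeta$ is constant. Fix $r_0>0$ and a nonnegative $\psi_0\in C_c^\infty(-\frac12,\frac12)$, and define
\[
\fp(v)=\int_0^{r_0}\psi_0(v_3)\,w\,dr .
\]
We normalize $\psi_0$ so that $\fp=W$ when $W$ is a constant with $|W|<r_0/4$. The functional $\fp$ is smooth on $H^2$ maps. Its variation in a direction $X$ is denoted by $\delta\fp$.

\begin{lemma}\label{bub}
There is an absolute $\varepsilon_0>0$ with the following property. Suppose that $v(0)=e_3$, $\|q\|_{r_0}\le\varepsilon_0$, and $v_3$ has a first zero $\lambda<r_0/4$. Put
\[
p=W(\lambda),\qquad \gamma=\frac r{\lambda^2+r^2},\qquad l=\log\Big(e+\frac r\lambda\Big),\qquad \bar r=\max\{r,\lambda\}.
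\]
Then $|p|=\lambda$, and the following hold on $(0,r_0)$.

{\rm(a)} $|W-p|\le C\bar r\|q\|_{\bar r}$ for $r\ge\lambda/10$. Also $v_3>\frac12$ for $r<\lambda/4$, $v_3<-\frac12$ for $r>4\lambda$, and $|w|\le C(\min\{1,\lambda/r\}+\|q\|_r)$.

{\rm(b)} The function $\gamma_0=\exp\int_\lambda^rv_3\,dr/r$ satisfies $\gamma_0\simeq\lambda\gamma$. For $\psi$ as in \eqref{coer},
\[
|\psi(r)|\le C\sqrt{l(r)}\,\|B^*\psi\|_r,\qquad \|\psi/r\|_R\le C\,l(R)\|B^*\psi\|_R .
\]

{\rm(c)} Let $X$ be a tangent field, $Q=BX$, $\delta W=r\,d\zeta(X)$ and $y=\delta W(\lambda)$. Then
\[
|X|\le C(|y|\gamma+\|Q\|),\qquad |\delta W-y|\le C(\|q\|_{\bar r}|y|+\bar r\|Q\|)\quad(r\ge\lambda/10).
\]

{\rm(d)} $|\fp-p|\le\lambda/4$ and $|\delta\fp-y|\le|y|/4+C\lambda\|Q\|$.
\end{lemma}

\begin{proof}
We have $W_r=r\,d\zeta(q)$, so $|W_r|\le Cr|q|$ as long as $|\zeta|\le20$. A continuity argument starting at $\lambda$ gives (a) for $r\ge\lambda/10$. For smaller $r$ use $v_{3,r}\le r|q|^2/4$.

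By \eqref{stat}, $\|\nabla d\|_{r_0}\le C$. Hence
\begin{equation}\label{neck}
\int_0^\lambda(1-v_3)\frac{dr}r+\int_\lambda^{r_0}(1+v_3)\frac{dr}r\le C\|\xi/r\|_{r_0}^2\le C,
\end{equation}
which gives $\gamma_0\simeq\lambda\gamma$. Now integrate
\begin{equation}\label{ode}
\big|\partial_r(r\gamma_0|\psi|)\big|\le r\gamma_0|B^*\psi|
\end{equation}
from $0$. The Cauchy--Schwarz inequality gives the pointwise bound in (b). This bound on $(\lambda,R)$ and Hardy's inequality on $(0,\lambda)$ give the second one.

The variation of $q$ in the direction $X$ is $Q$, and $|\nabla d\zeta|\le C|\xi|$ where $|\zeta|\le20$. Therefore $|\delta W_r|\le Cr|Q|+C|\xi||q||\delta W|$. Since $\int_0^r|\xi||q|\,dr\le C\|q\|_r$, Gronwall's inequality gives (c) for $r\ge\lambda/10$. For $r\le\lambda$, integrate $|\partial_r(|X|/\gamma_0)|\le|Q|/\gamma_0$ from $\lambda$.

The integrand of $\fp$ is a smooth function of $W/r$ and is supported in $[\lambda/4,4\lambda]$. Comparing with $W\equiv p$ and $\delta W\equiv y$ gives (d) if $\varepsilon_0$ is small.
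\end{proof}

We shall also use the backward uniqueness theorem of Bardos--Tartar \cite{BT}. Let $\sA$ be a positive self-adjoint operator on a Hilbert space $\sH$, and let $\sV=D(\sA^{1/2})$. Suppose that $\psi\in L^2_tD(\sA)\cap H^1_t\sH$ satisfies $\|\psi_t+\sA\psi\|_\sH\le b(t)\|\psi\|_\sV$ with $b\in L^2$. If $\psi$ vanishes at the final time, then $\psi\equiv0$.

\section{Local existence and uniqueness of solutions}

Let $\mathcal H=L^2(\varrho r^3dr)$. Let $\mathcal V$ be the Hilbert space of functions $\Om$ that vanish at infinity and have $\|r\Om_r\|+\|\Om\|_{\mathcal H}<\infty$. Let $\mathcal V_1\subset\mathcal V$ be the orthogonal complement of the functions that vanish in $\mathcal H$. Then $\mathcal V_1$ embeds densely in $\mathcal H$, and the form $\|r\Om_r\|^2$ defines a nonnegative self-adjoint operator $\mathcal A$. On its domain, $(r^3\Om_r)_r=-\varrho r^3\mathcal A\Om$, so that
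\begin{equation}\label{ell}
\|\Om_r\|+\|\nabla^2(\Om x^\perp)\|_{L^2}\le C\|\mathcal A\Om\|_{\mathcal H}.
\end{equation}
Put $\Om^\sharp=-\int_r^\infty j\,r^{-3}dr$ and $\Om^\flat=\Om-\Om^\sharp$. The second equation of \eqref{red} says that $\Om^\flat\in\mathcal V_1$ and $\Om^\flat_t+\mathcal A\Om^\flat=-\Om^\sharp_t$. We use the unknown $z=(d-e_\infty,\Om^\flat)$ and the spaces
\[
\sH=H^1_{eq}\times\mathcal H,\qquad \sV=H^2_{eq}\times\mathcal V_1,
\]
where the subscript indicates equivariant $\R^3$-valued maps. The tangent space at $z$ consists of the elements of $\sH$ whose first component is pointwise orthogonal to $d$.

\begin{theorem}\label{loc}
{\rm(i)} Every datum in $\mathcal X$ has a unique maximal strong solution. The time $T^*$ is lower semicontinuous, and on compact subintervals of $[0,T^*)$ the solution depends smoothly on the datum. If $T^*<\infty$, then $\|z(t)\|_\sV\to\infty$ as $t\to T^*$.

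{\rm(ii)} There is an absolute $\varepsilon_1>0$ such that, if $T^*<\infty$, then $\limsup_{t\to T^*}\|\nabla d\|_R\ge\varepsilon_1$ for every $R>0$.

{\rm(iii)} For $t_1<t_2<T^*$, the linearized evolution from $t_1$ to $t_2$ is a bounded map between the tangent spaces, and it has dense range.
\end{theorem}

\begin{proof}
(i) The current $j=r\operatorname{Im}(\bar ww_r)$ is quadratic in $w$. Its variation in a direction $Y$ is $r\partial_r\operatorname{Im}(\bar wY)+2r\operatorname{Im}(\bar Yw_r)$. An integration by parts and Hardy's inequality give $\|r\,\delta\Om^\sharp\|\le C\||\nabla d|Y\|$. We also have $\|r\Om^\sharp_r\|\le C\|\nabla d\|_{L^4}^2$ and $\|\nabla^2(\Om^\sharp x^\perp)\|\le C\||\nabla d||\nabla^2d|\|$.

Substitute the director equation for $d_t$ in $\Om^\sharp_t$. The system becomes
\[
z_t+\sA z=\mathsf F(z),\qquad \sA=(1-\Delta)\oplus(1+\mathcal A),
\]
where $\mathsf F$ is a polynomial and $\sV=D(\sA^{1/2})$. We use \eqref{hardy}, \eqref{ell}, Ladyzhenskaya's inequality and $\|\nabla d\|_{L^\infty}^2\le C\|\nabla d\|\|\nabla^3d\|$. They show that each multilinear term of $\mathsf F$ is bounded in $\sH$ by products of the $\sV$ norms of its arguments, in which at most one factor $\|z_i\|_\sV$ is replaced by $\|z_i\|_\sV^{1/2}\|\sA z_i\|_\sH^{1/2}$. The contraction principle in $L^2_tD(\sA)\cap H^1_t\sH$ now gives (i). The constraint $|d|=1$ persists because $|d|^2-1$ solves a linear parabolic equation.

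(ii) The energy law bounds $\|z\|_\sH$ on finite time intervals. The same inequalities, together with $|\nabla d|^2\le|\Delta d|$, then give
\[
\|\mathsf F(z)\|_\sH\le C(1+\|z\|_\sV)(1+\|\sA z\|_\sH^{1/2}),\qquad \frac d{dt}\|z\|_\sV^2\le C(1+\|z\|_\sV^4).
\]
Since $\|z\|_\sV\le C(1+\|\nabla^2d\|+\|r\Om_r\|)$, blow-up forces $\int^{T^*}\|\nabla^2d\|^2dt=\infty$. Suppose that $\|\nabla d\|_R\le\varepsilon_1$ near $T^*$. Use Ladyzhenskaya's inequality for $r<R$ and the one-dimensional Sobolev inequality for $r>R/2$. They give
\[
\|\nabla^2d\|^2=\|\tau\|^2+\int|\nabla d|^4\le\|\tau\|^2+\tfrac12\|\nabla^2d\|^2+C,
\]
which is a contradiction.

(iii) In the linearized terms we put the extra regularity on the solution. For instance, with $X$ the variation of $d$, we estimate $\nabla^2d\,\nabla X$ and $\nabla u\,\nabla X$ in $L^4\times L^4$, and $\nabla d\,\nabla^2X$ in $L^\infty\times L^2$. This gives $\|\mathsf F'(z)\|_{\sV\to\sH}\le b(t):=C(1+\|\sA z\|_\sH^{1/2})$, and $b\in L^2_t$.

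Extend the linearized equation from tangent fields to fields $X+nd$ by requiring $n_t=\Delta n$. Since $(\partial_t-\Delta)(nd)=n(d_t-\Delta d)-2\nabla n\cdot\nabla d$, the extended equation has the form $Y_t+\sA Y=\mathsf B(t)Y$ with $\|\mathsf B\|_{\sV\to\sH}\le Cb$. Its evolution is therefore bounded on $\sH$. If $\psi$ solves the adjoint equation, then $\sA^{-1/2}\psi$ satisfies the hypothesis of the Bardos--Tartar theorem in reversed time. So the adjoint evolution is injective, and the evolution has dense range. The tangential and normal parts are decoupled, which proves (iii).
\end{proof}

\section{A priori estimates near a singular time}

In this section we fix a strong solution with $T=T^*<\infty$. The value $v(0,t)=\pm e_3$ does not depend on $t$. After a reflection of the sphere we may assume that it is $e_3$. Constants may depend on the solution, and all statements concern $t$ close to $T$. Put
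\[
h=T-t,\qquad s=-\log h,\qquad g=e^{-r^2/4h},\qquad H=\int g(1+v_3),\qquad \eta=H/h .
\]
Thus $\partial_s=h\partial_t$.

\subsection{Lower order estimates}

\begin{lemma}\label{one}
For every small $\varepsilon_0>0$ there is $r_0>0$ such that $\|q\|_{r_0}\le\varepsilon_0$ for all $t$ near $T$. The first zero $\lambda(t)$ of $v_3$ exists, $\lambda^2\le CH$, and $\eta\to0$. Moreover,
\begin{equation}\label{q4}
\|D_rq\|^2+\|\xi q/r\|^2+\|q\|_{L^4}^4\le C(1+\|\tau\|^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varepsilon(t)^2=\int_t^T(\|\tau\|^2+\|r\Om_r\|^2)\,dt'$, which tends to zero. By \eqref{wq} and \eqref{hardy}, for $t<t'<T$,
\begin{equation}\label{prop}
\|q(t')\|_{R/2}^2\le\|q(t)\|_R^2+C\varepsilon(t)\big(\varepsilon(t)+\sqrt{t'-t}/R\big).
\end{equation}
If $\|q\|_R\le\varepsilon_0$, the localized Ladyzhenskaya inequality (as in \cite{St}) gives
\[
\int\chi_R^2|q|^4\le C\varepsilon_0^2\int(\chi_R^2|D_rq|^2+|\chi_R'|^2|q|^2).
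\]
Hence \eqref{coer} yields
\begin{equation}\label{lc}
\|D_rq\|_{R/2}^2+\|\xi q/r\|_{R/2}^2\le C(\|\tau\|^2+R^{-2}).
\end{equation}
Choose $t_n\uparrow T$ with $h_n\|\tau(t_n)\|^2\to0$. Let $R_n$ be the largest $R\le\sqrt{h_n}$ such that $\|q(t_n)\|_R\le\varepsilon_0/2$. If $R_n/\sqrt{h_n}$ does not tend to zero, then \eqref{prop} gives the first assertion with $r_0=R_n/2$ for a suitable $n$.

Suppose instead that $R_n/\sqrt{h_n}\to0$. Rescale parabolically so that $t_n=0$ and $R_n=1$. The rescaled solutions exist for $0\le t\le1$, their dissipation on this interval tends to zero, and $\|\tau(0)\|\to0$. Along a subsequence, $v(0)$ converges in $C^1_{loc}(0,\infty)$ to a finite-energy map $v^\infty$ with $\tau=0$. By \eqref{lc}, $q$ does not concentrate at the origin, so $\|q^\infty\|_1=\varepsilon_0/2$.

For $v^\infty$, both $j$ and $r^2|v_r|^2-|\xi|^2$ are constant, and they vanish because the energy is finite. Thus $v_r=\pm\xi/r$, and the sign is $+$ because $q^\infty\ne0$. Consequently $v^\infty(0+)=-e_3$, $w^\infty=c_*r+O(r^3)$ with $c_*\ne0$, and $\vartheta(q^\infty)\to4c_*$ as $r\to0$.

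Since $\|v_t\|\le\|\tau\|+C\|r\Om_r\|$, we have $v(t)\to v^\infty$ locally uniformly in $r>0$, uniformly for $t\in[0,1]$. Integrate \eqref{mom} over $[0,1]$ with a fixed $R<1/4$. The left side tends to zero, and so do the terms containing $\tau_3$ and $\Om$. By \eqref{prop} and \eqref{lc},
\[
\int_0^R|w||q|^2dr\le\|\xi q/r\|_R\|q\|_R\le C\sqrt R\,(1+\|\tau\|^2).
\]
Therefore $\int\chi_R'\vartheta(q^\infty)\,dr=O(\sqrt R)$. Letting $R\to0$ gives $c_*=0$, a contradiction.

Now \eqref{q4} follows from \eqref{coer}, \eqref{lc} and the one-dimensional Sobolev inequality for $r\ge r_0/2$.

As $t\to T$, the map $v(t)$ converges locally uniformly in $r>0$ to a finite-energy map $v(T)$, and $\|v(t)-v(T)\|\le C\sqrt h\,\varepsilon(t)$. The limit $v(0+,T)$ is a pole. It cannot be $e_3$, by Theorem \ref{loc}(ii) and the identity $\|\nabla d\|_R^2=\|q\|_R^2+2(1-v_3(R))$. So it is $-e_3$. Hence $\lambda(t)$ exists and $H=o(h)$. Since $v_3\ge0$ on $(0,\lambda)$, we have $H\ge c\min\{\lambda^2,h\}$, and so $\lambda^2\le CH$.
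\end{proof}

From now on Lemma \ref{bub} applies, and $\cL=\log(\sqrt h/\lambda)\to\infty$. Define
\[
F=h\int g|q|^2,\qquad F_*=h\int g(1+v_3)|q|^2,\qquad H_*=\int g(1+v_3)^2,
\]
\[
\tau^*=\tau-\frac r{2h}q,\qquad \cT=h^2\int g|\tau^*|^2 .
\]
The function $g/h$ solves the backward heat equation, and $g\tau^*=-B^*(gq)$. We use $v_{3,t}=\Delta v_3+|\nabla d|^2v_3$ together with \eqref{stat}, \eqref{wq} and \eqref{wq2}. This gives
\begin{align}
H_s&=-(F-F_*)-\tfrac12H_*,\qquad &F_s&=-2\cT-F_*+2h^2\int g\,\Om_r\,q\cdot J\xi,\label{HF}\\
\cT&=h^2\int g|\tau|^2+F-F_*,\qquad &h\int g\,\tau^*\cdot\xi&=-(F-F_*).\label{TT}
\end{align}
Lemma \ref{bub}(a) gives the first of the two inequalities
\begin{equation}\label{tight}
\lambda^2\cL\le C(H+F),\qquad \int g\,\frac{r^2}h(1+v_3)\le C(H+F).
\end{equation}
For the second, write $rg=-2hg_r$, integrate by parts, and use $v_{3,r}\le|\xi||q|$ and $|\xi|^2\le2(1+v_3)$.

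\emph{Convention.} The letter $\beta$ denotes any nonnegative function of $s$ such that $\int_s^\infty\beta\le Ce^{-cs}$ for some $c>0$. This class is stable under sums, square roots and multiplication by powers of $s$.

\begin{lemma}\label{sub}
There is $\alpha\in(0,\frac14)$ such that, with $g_\alpha=(1+r^2/h)^{-\alpha}$,
\begin{gather}
\int g_\alpha|q|^2+\eta\le Ch^{\alpha/2},\label{s1}\\
h\int g_\alpha\Big(|\tau|^2+r^2\Om_r^2+\frac{j^2}{r^4}\Big)+h\sup_{r\ge\sqrt h}|q|^2+\frac{F+\cT}h\le\beta .\label{s2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\chi=e^{h\Delta}|x|^{-2\alpha}$. This weight is nonincreasing in $r$ and satisfies $\chi_t+\Delta\chi=0$. With constants independent of $\alpha<\frac14$,
\[
\chi\simeq(h+r^2)^{-\alpha},\qquad \sqrt{h+r^2}\,|\chi_r|+(h+r^2)|\chi_t|\le C\alpha\chi .
\]
Let $\mathcal F=\int\chi(|q|^2+\varrho r^2\Om^2)$. Test the fluid equation with $\chi\Om$ and add \eqref{wq} and \eqref{wq2}. The terms $\int\chi\Om_rj\,dr$ cancel. For small $\alpha$, Hardy's inequality gives $\int\chi\Om^2\le C\int\chi r^2\Om_r^2$. Also $|j|\le r|\xi||q|$. Hence
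\[
\frac12\dot{\mathcal F}+\int\chi(|\tau|^2+r^2\Om_r^2)\le C\alpha\Big(\int\chi r^2\Om_r^2+\mathcal Q\Big),\qquad
\mathcal Q=\int\chi\Big(|D_rq|^2+\frac{1+v_3}{r^2}|q|^2\Big).
\]
By Ladyzhenskaya's inequality,
\[
\int\chi|q|^4\le C\|q\|_{L^4}^2\,\mathcal F^{1/2}(\mathcal Q+\alpha^2\mathcal F/h)^{1/2}.
\]
So \eqref{coer} gives $\mathcal Q\le2\int\chi|\tau|^2+(C\|q\|_{L^4}^4+\alpha^2/h)\mathcal F$. For small $\alpha$ we obtain
\[
\dot{\mathcal F}+\int\chi(|\tau|^2+r^2\Om_r^2)\le\Big(C\|q\|_{L^4}^4+\frac\alpha{2h}\Big)\mathcal F .
\]
By \eqref{q4} and Gronwall's inequality, $\mathcal F$ and the time integral of the dissipation up to time $t$ are $O(h^{-\alpha/2})$. Since $g_\alpha\simeq h^\alpha\chi$, this proves the bound on $q$ in \eqref{s1}. Together with \eqref{hardy} and \eqref{TT}, it also bounds the first and last terms of \eqref{s2}. For $r\ge\sqrt h$, the Sobolev inequality on $(r,2r)$ gives
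\[
h|q(r)|^2\le Ch^{\alpha/4}(1+\sqrt h\,\|D_rq\|),
\]
and the right side is of class $\beta$ by \eqref{q4}.

Finally, Lemma \ref{bub}(a) gives $H_*\le C\lambda^2+Ch^{1+\alpha}$. By \eqref{HF} and \eqref{tight}, $H_s\ge-\frac12H-Ch^{1+\alpha/2}$. Multiply by $e^{s/2}$ and integrate from $s$ to $\infty$, using $H=o(h)$. This gives $H\le Ch^{1+\alpha/2}$.
\end{proof}

\subsection{The frequency function and the size of the bubble}

Put
\[
\mu=\frac{F-F_*}H,\qquad \kappa=\frac{H_*}{2H}\in(0,1),\qquad \nu=\mu+\kappa,\qquad \Theta=\log\frac1H .
\]
Then $|\mu|\le F/H$, $\Theta_s=\nu$ and $\eta_s=(1-\nu)\eta$. Since $\int g|\xi|^2=2(1-\kappa)H$, \eqref{TT} gives the orthogonal decomposition
\begin{equation}\label{orth}
\cT=\cZ+\frac{\mu^2H}{2(1-\kappa)},\qquad \cZ=h^2\int g\Big|\tau^*+\frac{\mu\,\xi}{2h(1-\kappa)}\Big|^2 .
\end{equation}

\begin{lemma}\label{freq}
We have $F\le CH$, $\Theta\le Cs$ and $\kappa\to0$. There is a number $N_\infty\ge1$ such that $\int_s^{s+1}|\mu-N_\infty|\,ds'\to0$. There is a decomposition $\Om=\Om_1+\Om_2$ such that
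\begin{equation}\label{dec}
\int^\infty\frac{\cZ+h^2\|r\Om_{1,r}\|^2}H\,ds<\infty,\qquad h^2\|\Om_2\|_{H^1}^2\le\beta .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: convexity.} We claim that
\begin{equation}\label{conv}
\cZ_0:=\frac{2\cT}H-\mu\nu\ge\frac\cZ H .
\end{equation}
If $\mu\le0$ or $\nu\ge1$, this follows from \eqref{orth}, because
\[
\frac{\mu^2}{1-\kappa}-\mu\nu=\frac{\mu\kappa(\nu-1)}{1-\kappa}\ge0 .
\]
Otherwise $\mu\nu\le\mu\le\cT/H$ by \eqref{TT}, and the claim follows from $\cT\ge\cZ$.

\emph{Step 2: the term $F_*$.} There is a radius in $(\sqrt h/2,\sqrt h)$ at which $h^2|q|^2\le CF$. Integrate \eqref{ode} from this radius when $r\ge\lambda$, and use Lemma \ref{bub}(b) when $r\le\lambda$. This gives
\begin{equation}\label{pw}
h^2|q|^2\le C\log(e+1/r)\,(F+\cT)\qquad(r\le\sqrt h).
\end{equation}
With \eqref{log} and \eqref{s2} we obtain
\begin{equation}\label{Fs}
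\frac{F_*}H\le\beta+C\Theta\,\frac{F+\cT}h .
\end{equation}
Next, $\mu H=-h\int gv_3|q|^2$, and $v_3>0$ only if $r<4\lambda$ or $r>r_0$. So Lemma \ref{bub}(b), the bound $\lambda^2\le CH$ and \eqref{s2} give $\nu\ge\mu\ge-\beta$. Integrating $(\eta^{1/4})_s=\frac14(1-\nu)\eta^{1/4}$ and using \eqref{s1}, we find
\begin{equation}\label{eta}
\eta^{1/4}(1+\nu_+)\le\beta,\qquad \Theta=s+\log(1/\eta)=o(\eta^{-1/4}).
\end{equation}

\emph{Step 3: splitting the swirl.} Let $t_1$ be a time to be chosen, with corresponding value $s_1$. Let $\Om_1$ solve the linear problem
\[
\varrho r^3\big(\Om_{1,t}+h^{-1}\eta^{-1/2}\Om_1\big)=(r^3\Om_{1,r}-gj)_r,\qquad r^3\Om_{1,r}=gj\ \text{ at }t=t_1 .
\]
It is solved by means of $\mathcal A$, as in Section 3. Put $\cK=h\|\Om_1\|_{\mathcal H}^2$ and $\Om_2=\Om-\Om_1$. The work of the force on $\Om_1$ cancels the contribution of $\Om_1$ to \eqref{HF}. After an integration by parts in the contribution of $\Om_2$, we get
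\[
(F+\cK)_s\le-2\cT-2\eta^{-1/2}\cK-2h^2\|r\Om_{1,r}\|^2-2h^2\int g\,\Om_2\,\tau^*\cdot J\xi .
\]
Since $\xi\perp J\xi$, \eqref{log} bounds the last term by $\frac14\cZ+CH\Theta h^2\|\Om_2\|_{H^1}^2$. Define the frequency
\[
N=\frac{F+\cK}H=\mu+\frac{F_*+\cK}H .
\]
By \eqref{conv},
\begin{equation}\label{N1}
N_s+\frac34\cZ_0+\frac{2\eta^{-1/2}\cK+2h^2\|r\Om_{1,r}\|^2}H\le\nu\,\frac{F_*+\cK}H+C\Theta h^2\|\Om_2\|_{H^1}^2 .
\end{equation}

To estimate $\Om_2$, write $\Om_2=\Om_2^\sharp+\Om_2^\flat$ with $\Om_2^\sharp=-\int_r^\infty(1-g)j\,r^{-3}dr$. Then
\begin{equation}\label{O2}
\partial_t\Om_2^\flat+\mathcal A\Om_2^\flat=h^{-1}\eta^{-1/2}\Om_1-\partial_t\Om_2^\sharp .
\end{equation}
The function $\omega=(1-g)/r$ satisfies $r^2|(\omega/r)_r|+r|g_t|\le C\omega$ and $h\omega^2\le Cg_\alpha$. By \eqref{jt} and an integration by parts,
\[
|\partial_t\Om_2^\sharp|\le\frac{C\omega|\tau|}r+C\int_r^\infty\omega\Big(|\tau|+r|\Om_r|+\frac{|j|}{r^2}+r|v_r||\tau|\Big)\frac{dr}{r^2}.
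\]
The operator $f\mapsto r\int_r^\infty f\,r^{-2}dr$ maps both $L^2(r\,dr)$ and $L^1(dr)$ into $L^2(r\,dr)$. We use the second bound for the term $\omega r|v_r||\tau|$. Then \eqref{s2} and \eqref{hardy} give
\[
h^2\|r\,\partial_t\Om_2^\sharp\|^2+h^2\|\Om_2^\sharp\|_{H^1}^2\le\beta .
\]
Test \eqref{O2} with $\mathcal A\Om_2^\flat$ and use \eqref{ell}. For $\cW=h\|r\Om^\flat_{2,r}\|^2$ we obtain
\begin{equation}\label{W}
\cW_s+c_1\big(\cW+h^2\|\Om_2\|_{H^1}^2\big)\le C\frac\cK H+\beta .
\end{equation}
So far, none of the constants or functions $\beta$ depends on $t_1$.

\emph{Step 4: the frequency is bounded.} Suppose that $N+1\le\eta^{-1/2}$. Then $\nu\le N+1\le\eta^{-1/2}$, so the term $\nu\cK/H$ in \eqref{N1} is absorbed on the left. By \eqref{Fs}, \eqref{conv} and \eqref{eta},
\[
\nu_+\frac{F_*}H\le(N+1)\beta+C\nu_+\Theta\eta\,(N+\cZ_0+N\nu_+)\le(N+1)\beta+C\eta^{1/4}\cZ_0 .
\]
Therefore
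\begin{equation}\label{N2}
N_s+\frac12\cZ_0+\frac{\eta^{-1/2}\cK+h^2\|r\Om_{1,r}\|^2}H\le(N+1)\beta+C\Theta h^2\|\Om_2\|_{H^1}^2 .
\end{equation}

We now choose $s_1$. Since $\eta\to0$, there are arbitrarily large $\bar s$ such that $\eta(s)\le\eta(\bar s)$ for all $s\ge\bar s$. Choose $s_1\in[\bar s-1,\bar s]$ at which $h(\|\tau\|^2+\|r\Om_r\|^2)$ and the function $\beta$ in \eqref{Fs} are $o(1)$ as $\bar s\to\infty$. Because $(\log\eta)_s\le1+\beta$, we have $\eta(s)\le C\eta(s_1)$ for all $s\ge s_1$.

At $s=s_1$, Hardy's inequality gives $\cK\le CF_*$. Moreover $r^3\Om^\flat_{2,r}=r^3\Om_r-j$, so $\cW=o(1)$. Also $(F+\cT)/h=o(1)$. Hence \eqref{orth} gives $\mu^2\le2\cT/H=o(\eta^{-1})$, and \eqref{Fs} gives $F_*/H\le C\Theta$. Thus $N(s_1)=o(\eta(s_1)^{-1/2})$.

Set $\bar N=c_0\eta(s_1)^{-1/2}$ and
\[
\mathcal N=N+C_1(\Theta+\bar N/c_1)\cW .
\]
Here $C_1$ is large and then $c_0$ is small, both independently of $s_1$. As long as $N+1\le\bar N$, inequality \eqref{N2} holds, $\Theta_s\le\bar N$, and $\Theta\le\bar N(1+s-s_1)$. Add to \eqref{N2} the corresponding multiple of \eqref{W}. The choice of $C_1$ absorbs the term containing $\Om_2$. The term $C_1\Theta_s\cW$ is absorbed by $C_1\bar N\cW$. The choice of $c_0$ and \eqref{eta} absorb the source $\cK/H$. We get
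\[
\mathcal N_s+\frac12\Big(\cZ_0+\frac{\eta^{-1/2}\cK+h^2\|r\Om_{1,r}\|^2}H\Big)\le C\bar N(1+s)\beta .
\]
Since $\mathcal N(s_1)=o(\bar N)$ and $\int_{s_1}^\infty(1+s)\beta\,ds=o(1)$, it follows that $N=o(\bar N)$. By continuity, for $\bar s$ large the bound $N+1\le\bar N$ holds for all $s\ge s_1$.

\emph{Step 5: conclusion.} Fix such an $s_1$. We have proved $F\le CH$, $\Theta\le Cs$ and the first part of \eqref{dec}. We have also proved $\int^\infty\eta^{-1/2}\cK H^{-1}ds<\infty$, so $\cK/H\le\beta$. Then \eqref{W} gives the second part of \eqref{dec}. By \eqref{N2}, $N_s\le\beta$, so $N$ has a limit $N_\infty$. By \eqref{Fs} and \eqref{s2}, $0\le N-\mu\le\beta$.

For fixed $A$, Lemma \ref{bub}(a) and \eqref{s1} show that the region $r\le A\sqrt h$ contributes at most $C\lambda^2+o(H)$ to $H_*$. By \eqref{tight}, $\lambda^2=o(H)$, and the remaining region contributes at most $CH/A^2$. So $\kappa\to0$. Finally $\Theta/s\to N_\infty$, and $H\le Ch$ gives $N_\infty\ge1$.
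\end{proof}

In particular, $H(s+s')/H(s)\to e^{-N_\infty s'}$ locally uniformly in $s'$. From \eqref{orth} and Lemma \ref{bub}(a) we also get
\begin{equation}\label{tau}
h^2\|\tau\|_R^2\le C\big(\cZ+\lambda^2\cL+R^2H/h\big)\qquad(R\le\sqrt h).
\end{equation}
Let $I_k$ be the time interval on which $2^{-k-1}\le h\le2^{-k}$.

\begin{lemma}\label{rate}
There is an integer $m\ge1$ such that $N_\infty=2m$, and $\lambda\cL\simeq\sqrt H$. Consequently
\[
\lambda=h^{m+o(1)},\qquad \cL=(m-\tfrac12+o(1))s .
\]
\end{lemma}

\begin{proof}
Let $4\lambda\le R\le\sqrt h$. Since $(1-v_3)w=(1-v_3)^2W/r$, Lemma \ref{bub}(a) and \eqref{neck} give
\begin{equation}\label{M1}
M_R=4p\log(R/\lambda)+O\big(\lambda+R\sqrt{H/h}\big).
\end{equation}
Lemma \ref{bub}(a) also gives $\int_0^{\sqrt h}|w|\log(e+1/r)\,dr\le Cs^2\sqrt H$. In \eqref{mom}, we combine this with \eqref{pw} for the term $|q|^2$, and with \eqref{log} and \eqref{dec} for $\Om_2$. For $\tau_3$ and $\Om_1$ we use $\|w/r\|\le C$ and \eqref{hardy}. The result is
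\begin{equation}\label{M2}
\Big|\dot M_R+\int\chi_R'\,\vartheta(q)\,dr\Big|\le C\big(\|\tau\|_R+\|r\Om_{1,r}\|\big)+\beta\sqrt H/h .
\end{equation}
Take $R=2^{-(k+1)/2}$ on $I_k$. By \eqref{dec}, \eqref{tau} and \eqref{tight}, the oscillation of $p\cL$ on $I_k$ is $O(\sqrt H)$. Since $p\cL\to0$ and $H$ decays geometrically, summation over $k$ gives
\begin{equation}\label{up}
\lambda\cL\le C\sqrt H .
\end{equation}

For the lower bound, take any $t_n\uparrow T$, put $H_n=H(t_n)$, and define
\[
w_n(r,\sigma)=\sqrt{h_n/H_n}\;w(\sqrt{h_n}\,r,\,T-\sigma h_n),\qquad 0<\sigma\le1 .
\]
On compact subsets of $\{r>0,\sigma>0\}$, the functions $w_n$ are bounded in $L^\infty H^1\cap H^1L^2$, and the rescaled $v$ tends to $-e_3$. The rescaled $\Om$ tends to zero in $L^2L^\infty$ there, by \eqref{hardy}. So a subsequence of $w_n$ converges locally uniformly to a function $w_\infty$. Put $q_\infty=\partial_rw_\infty+w_\infty/r$. Passing to the limit in \eqref{red}, and in \eqref{orth} by means of \eqref{dec}, we obtain
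\begin{equation}\label{lim}
-\partial_\sigma w_\infty=\partial_rq_\infty=\frac r{2\sigma}q_\infty-\frac{N_\infty}{2\sigma}w_\infty .
\end{equation}
No part of $H$ escapes to infinity, by \eqref{tight}. No part concentrates at $r=0$, because $\lambda^2\cL=o(H)$ by \eqref{up}. Hence $w_\infty(\cdot,1)\ne0$. By Lemma \ref{bub}(a), $w_\infty$ is bounded near $r=0$.

By \eqref{lim}, $rw_\infty$ is self-similar, and $q_\infty=\sigma^{N_\infty/2-1}\Psi(r/\sqrt\sigma)$. The function $\Psi$ is nonzero, is $C^1$ up to $r=0$, belongs to $L^2(e^{-r^2/4}r\,dr)$, and solves
\[
\Psi''+\Big(\frac1r-\frac r2\Big)\Psi'=\Big(1-\frac{N_\infty}2\Big)\Psi .
\]
This is Laguerre's equation in the variable $r^2/4$. Therefore $N_\infty=2m$ for an integer $m\ge1$, and $\Psi$ is a multiple of the Laguerre polynomial of degree $m-1$. In particular $\Psi(0)\ne0$.

Fix $\sigma_0\in(0,1)$. Use \eqref{M1} and \eqref{M2} with $R=\delta\sqrt{h_n}$, integrate over $\sigma\in[\sigma_0,1]$, and divide by $\sqrt{H_n}$. Let $n\to\infty$ and then $\delta\to0$. The error terms vanish by \eqref{dec}, \eqref{tau} and \eqref{up}, and we get
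\[
\frac{4(p\cL)(T-\sigma_0h_n)-4(p\cL)(t_n)}{\sqrt{H_n}}\longrightarrow2\Psi(0)\int_{\sigma_0}^1\sigma^{m-1}d\sigma .
\]
By \eqref{up}, the first term is $O(\sigma_0^m)$ in the limit. Letting $\sigma_0\to0$ shows that $(\lambda\cL)(t_n)/\sqrt{H_n}\to|\Psi(0)|/2m>0$. The sequence $t_n$ was arbitrary, so $\lambda\cL\simeq\sqrt H$. The last assertions follow from $H=h^{2m+o(1)}$.
\end{proof}

The coefficients of the linearized system will be controlled by two quantities. With $\ell=\sqrt{h/s}$, put
\begin{align*}
\Lambda&=\frac{\|\tau\|_\ell+\|r\Om_{1,r}\|}\lambda+\frac{\sqrt s\,\|\tau\|}\ell+s^2\|\Om_2\|_{H^1},\\
\Xi&=1+\|\tau\|^2+\|r\Om_r\|^2+\|q\|_{L^4}^4+\|q/r\|^2+s^2\|r\Om_{1,r}\|^2+\|\Om_2\|_{H^1}+hs\|\Om_2\|_{H^1}^2 .
\end{align*}

\begin{lemma}\label{coef}
We have $\int_{I_k}h\Lambda^2dt=o(k^2)$ and $\int^T\Xi\,dt<\infty$. Moreover,
\[
\|\gamma\tau\|_{r_0}+\|\gamma q/r\|_{r_0}+\|\gamma|q|^2\|_{r_0}\le C\Lambda,\qquad |\dot\fp|\le C\Lambda|\fp| .
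\]
\end{lemma}

\begin{proof}
Since $H/\lambda^2\simeq s^2$, the first assertion follows from \eqref{dec}, \eqref{tau} and $\int_{I_k}\|\tau\|^2dt\to0$. By Lemma \ref{bub}(b) and \eqref{s2},
\[
\|q/r\|^2\le Cs^2\|\tau\|_{\sqrt h}^2+Cs\sup_{r\ge\sqrt h}|q|^2+C\le\beta/h+C .
\]
The other terms of $\Xi$ are integrable by \eqref{q4}, \eqref{s1} and \eqref{dec}.

For the weighted norms, split at $r=\ell$ and use $|q|\le C\sqrt l\,\|\tau\|_r$ and $l\le Cs$. Finally, $|\dot\fp|\le C\int_{\lambda/4}^{4\lambda}|v_t|\,dr\le C\lambda\Lambda$ by \eqref{hardy} and \eqref{log}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{stir}}

\subsection{Estimates for the linearized system}

We keep the solution of Section 4. Let $(X,U)=\partial_\theta(v,\Om)|_{\theta=0}$ be the variation along a smooth family of solutions through it. Let $Q=BX$ and $y$ be as in Lemma \ref{bub}(c), and put
\[
\cE=\|X\|^2+\|Q\|^2+\|U\|_{\mathcal H}^2,\qquad \cG=\|B^*Q\|^2+\|rU_r\|^2 .
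\]

\begin{lemma}\label{lin}
Given $C_0$, let $k_0$ be sufficiently large and $t_*=T-2^{-k_0}$. If $h\cE\le C_0|y|^2$ at $t=t_*$, then
\[
|\delta\fp(t)|\ge\tfrac14(2^{k_0}h)^{1/10}|y(t_*)|\qquad(t_*\le t<T).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the energy.} Write $a=|\nabla d|\simeq|q|+|\xi|/r$. Differentiate \eqref{red} and \eqref{qt} with respect to $\theta$. The covariant derivatives commute up to the curvature of the sphere, so
\begin{align*}
D_tX&=-B^*Q+G_1+UJ\xi-\Om v_3JX,\\
D_tQ&=B(-B^*Q+G_1)+U_rJ\xi-\Om v_3JQ+G_2,\\
\varrho r^3U_t&=(r^3U_r+r\,Q\cdot J\xi+rG_3)_r,
\end{align*}
where
\[
|G_1|\le Ca|q||X|,\qquad |G_2|\le C|X|\big(a|\tau|+|\Om_r|+|\Om||\xi||q|\big)+|U||q|,\qquad |G_3|\le|q||X| .
\]
Test the three equations with $X$, $Q$ and $U$. The terms $\int U_r\,Q\cdot J\xi$ cancel, and the terms containing $\Om v_3J$ vanish.

By Lemma \ref{bub}(c) and the Sobolev inequality for $r\ge r_0$,
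\begin{equation}\label{X}
|X|\le C\big(|y|\gamma\mathbf 1_{r<r_0}+\cE^{1/2}\big).
\end{equation}
Put $\cR=\Lambda|y|+(\Xi\cE)^{1/2}$. Lemma \ref{coef} gives
\[
\|aqX\|+\|\tau X\|+\|qX/r\|\le C\cR .
\]
By \eqref{coer} and Ladyzhenskaya's inequality, for every $\delta>0$,
\[
\|qQ\|^2\le\delta\cG+C_\delta\Xi\cE,\qquad \|aQ\|^2\le C(\cG+\Xi\cE).
\]
Lemma \ref{bub}(b) gives $\|\gamma Q/r\|_{r_0}\le C\cG^{1/2}/\lambda$ and $\|Q/r\|_{r_0}\le Cs\,\cG^{1/2}$. Splitting $\Om=\Om_1+\Om_2$ and using \eqref{X}, we deduce
\[
\int|Q||\Om_r||X|\le C\cG^{1/2}\cR+C\Xi\cE .
\]
The remaining terms are bounded as follows:
\begin{gather*}
\int|Q||X|a|\tau|\le\|aQ\|\|\tau X\|,\qquad \int|Q||X||\Om||\xi||q|\le C\|r\Om_r\|\|Q\|\|aqX\|,\\
\int|U||q||Q|\le C\|rU_r\|\|qQ\|,\qquad \int|U_r||G_3|\le\|rU_r\|\|qX/r\|,\qquad \|U\xi\|\le C\|rU_r\| .
\end{gather*}
Altogether, $\dot\cE+\cG\le C\cR^2$. Let $t_k=T-2^{-k}$. Since $\Xi$ is integrable, Gronwall's inequality gives
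\begin{equation}\label{A}
A_k:=\sup_{[t_*,t_{k+1}]}\cE+\int_{t_*}^{t_{k+1}}(\cG+\cR^2)\,dt\le C\cE(t_*)+C\int_{t_*}^{t_{k+1}}\Lambda^2|y|^2dt .
\end{equation}

\emph{Step 2: the moment.} On $I_k$ let $R=2^{-(k+1)/2}$ and $\mathcal M=\int\chi_R\,\vartheta(X)\,dr$. We have $\vartheta(X)=(1-v_3)^2\delta W/r$, and $\cL\|q\|_{\sqrt h}\to0$ by \eqref{s1}. So Lemma \ref{bub}(c) and \eqref{neck} give
\begin{equation}\label{M3}
\mathcal M=4\cL y+O\big(|y|+\sqrt{h\cE}\big).
\end{equation}
We use $\partial_t[\vartheta(X)]=\partial_\theta[\vartheta(v_t)]+d\vartheta(v_t,X)$, together with \eqref{vt} and $|\nabla\vartheta|\le C|\xi|$. This gives
\begin{align*}
|\dot{\mathcal M}|\le{}&C\int|\chi_R'|\big(|Q|+|q||X|\big)\,dr\\
&+C\int\chi_R\Big(|\xi||q||Q|+|q|^2|X|+|\xi||U|+|\xi||\tau||X|+(1-v_3)|\Om||X|\Big)dr .
\end{align*}
By \eqref{X}, the first integral is at most $C(\sqrt{\cE/h}+|y|/h)$. The next four terms are at most
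\[
C\big(\|aQ\|+\|qX/r\|+\|rU_r\|+\|\tau X\|\big)\le C(\cG^{1/2}+\cR).
\]
In the last term use \eqref{X} and \eqref{neck}, with \eqref{hardy} for $\Om_1$ and \eqref{log} for $\Om_2$. It is at most
\[
C\big(\lambda^{-1}\|r\Om_{1,r}\|+s^2\|\Om_2\|_{H^1}\big)|y|+C\big(s\|r\Om_{1,r}\|+\sqrt{hs}\,\|\Om_2\|_{H^1}\big)\cE^{1/2}\le C\cR .
\]
With $Y_k=\sup_{I_k}|y|$, we conclude that
\begin{equation}\label{osc}
\operatorname{osc}_{I_k}\mathcal M\le C\sqrt{2^{-k}A_k}+CY_k .
\end{equation}

\emph{Step 3: induction.} We claim that for all $k\ge k_0$,
\begin{equation}\label{ind}
\sup_{I_k}|y-y(t_k)|\le\tfrac1{20}|y(t_k)| .
\end{equation}
Assume this for the indices below $k$. Then $Y_i\le2(20/19)^{k-i}Y_k$ for $k_0\le i\le k$. Since $(20/19)^2<2$, \eqref{A} and Lemma \ref{coef} give
\[
2^{-k}A_k\le C\sum_{i=k_0}^k2^{i-k}\big(C_0+o(i^2)\big)Y_i^2=o(k^2)Y_k^2 .
\]
Here $o(\cdot)$ refers to $k_0\to\infty$ and is uniform in $k$. By Lemma \ref{rate}, $\cL\simeq k$ on $I_k$, and $\cL$ varies by $o(k)$ there. So \eqref{M3} and \eqref{osc} give $\operatorname{osc}_{I_k}y=o(1)Y_k$. This proves \eqref{ind}.

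It follows that $|y|\ge(19/20)^{k-k_0+1}|y(t_*)|$ and $\sqrt{h\cE}\le s|y|$ on $I_k$. Since $20/19<2^{1/10}$ and $\lambda s/\sqrt h\to0$, Lemma \ref{bub}(d) completes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

\begin{proposition}\label{baire}
Let $\mathcal O$ be an open subset of a separable Banach space $\mathcal Y$. Let $b\mapsto z_b(t_1)\in\sV$, $b\in\mathcal O$, be a smooth family of data at a time $t_1$, with $|d|=1$. Call $b$ exceptional if $T^*(b)<\infty$ and the range of the differential of the family at $b$ is not dense in the tangent space. If the exceptional set is meager, then for every $T<\infty$ the closed set $\{b:T^*(b)\le T\}$ has empty interior.
\end{proposition}

\begin{proof}
Let $b$ be non-exceptional with $T^*(b)\le T$. Apply Section 4 to its solution, with $h=T^*(b)-t$ and with $r_0$ rational.

At a fixed time, the solutions of $BX=0$ form a real plane parametrized by $y\in\mathbb C$. They satisfy $|X|\simeq|y|\gamma$ on $(0,r_0)$. For the pair $(\chi_{\sqrt h}X,\,U=0)$ we therefore have $h\cE\le\frac12C_0|y|^2$, with $C_0$ independent of time. Let $t_*$ be as in Lemma \ref{lin}. At this time $\cE$ and $y$ are continuous on the tangent space. By Theorem \ref{loc}(iii), there are $Z_1,Z_2$ in a fixed countable dense subset of $\mathcal Y$ such that, for all $c\in\R^2$, the variation in the direction $c\cdot Z=c_1Z_1+c_2Z_2$ satisfies
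\[
h\cE\le C_0|y|^2,\qquad |y|\ge|c|/2\qquad\text{at }t=t_* .
\]
Lemma \ref{lin} applies to all these variations. Also, by Lemma \ref{coef}, the total variation of $\arg\fp$ up to time $t$ is $O(s^2)$.

Consequently there are a rational time $t_0$ and an integer $n$ for which the following hold.
\begin{itemize}
\item[(A)] $t_0+1/n\le T^*(b)\le T$, and $\|z_b(t)\|_\sV\le n$ for $t\le t_0$.
\item[(B)] For $t_0\le t<T^*(b)$,
\[
\|q\|_{r_0}\le\varepsilon_0,\qquad h^n\le|\fp|\le h^{1/2},\qquad |\arg\fp(t)-\arg\fp(t_0)|\le h^{-1/8},
\]
where the argument is chosen continuously in time.
\item[(C)] For $t_0\le t<T^*(b)$ and $c\in\R^2$, $\ |\partial_b\fp(t)(c\cdot Z)|\ge h^{1/8}|c|$.
\end{itemize}
For each choice of $r_0,t_0,n,Z_1,Z_2$ and of the sign of $v_3(0)$, let $\mathcal S$ be the set of all $b\in\mathcal O$ that satisfy (A)--(C). There are countably many such sets.

Each $\mathcal S$ is closed in $\mathcal O$, and $T^*$ is continuous on it. Indeed, let $b_i\in\mathcal S$ with $b_i\to b$ and $T^*(b_i)\to T'$. By (A) and Theorem \ref{loc}(i), $t_0<T^*(b)\le T'$. Suppose that $T^*(b)<T'$. By (B), the solution for $b$ has $\|q\|_{r_0}\le\varepsilon_0$ and $|\fp|\ge c>0$ up to its singular time. This contradicts Lemmas \ref{one} and \ref{bub}(d). So $T^*(b)=T'$, and (A)--(C) pass to the limit.

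Suppose now that $\{T^*\le T\}$ has an interior point. By Baire's theorem, some $\mathcal S$ contains a ball centered at a point $b_0$. Shrink the ball so that $\arg\fp(t_0)$ varies by less than $1$ on it. Take $t$ close to $T^*(b_0)$, so that $\epsilon=|\fp(t;b_0)|$ is small. We solve
\[
\fp\big(t;\,b_0+c(\theta)\cdot Z\big)=e^{\ii\theta}\,\fp(t;b_0),\qquad c(0)=0 .
\]
By (C) and the inverse function theorem, this can be done locally. Along the curve, (B) gives $T^*-t\ge\epsilon^2$, and then (C) gives $|c'(\theta)|\le\epsilon^{3/4}$. Since $T^*$ is continuous on the ball, the curve extends to $\theta=3\epsilon^{-1/4}$. It remains in the ball, because $|c|\le3\epsilon^{1/2}$.

The function $\fp$ is continuous and nonzero on the rectangle formed by this curve and the time interval $[t_0,t]$. So the increment of its argument around the boundary of the rectangle is zero. By (B), this forces
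\[
3\epsilon^{-1/4}\le2\epsilon^{-1/4}+1,
\]
which is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set $\{T^*>T\}$ is open by Theorem \ref{loc}(i). Let $\mathcal O$ be the set of $(Y,\Om_0)\in H^2_{eq}\times\mathcal V$ with $\inf|e_\infty+Y|>0$. Associate to such a pair the datum
\[
d_0=\frac{e_\infty+Y}{|e_\infty+Y|},\qquad u_0=\Om_0x^\perp .
\]
This map is smooth and onto $\mathcal X$, and its differential has dense range in the tangent space at every point. By Proposition \ref{baire}, $\{T^*\le T\}$ has empty interior in $\mathcal O$, and hence in $\mathcal X$. Intersecting the sets $\{T^*>T\}$ over $T\in\mathbb N$ gives the second assertion.
\end{proof}

\subsection{The proof of Theorem \ref{stir}}

The force adds $r^2f$ to the right side of the second equation in \eqref{red}. Since $\inf\varrho>0$, this is a source in $L^2_t\sH$. So for $f$ in a neighborhood $\mathcal O$ of zero the solution exists on $[0,t_1]$, and $f\mapsto z(t_1)$ is smooth. By Proposition \ref{baire}, it suffices to show that the exceptional set is meager.

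\emph{Step 1: if $v_3j\ne0$ on a dense subset of $(0,\infty)\times(0,t_1)$, then $f$ is not exceptional.} Let $U$ be smooth with compact support in $(0,\infty)\times(0,t_1]$. Solve the linearized director equation with source $UJ\xi$ and $X(0)=0$, and define the variation of $f$ by the linearized fluid equation. This shows that every such $U$ occurs. The value $U(t_1)$ can be prescribed with an arbitrarily small effect on $X(t_1)$ in $H^1$. It therefore remains to show that the fields $X(t_1)$ are dense among tangent $H^1$ fields.

Take a functional that annihilates them, and let $\psi$ solve the adjoint of the linearized director equation with this final value. Then $\psi\in L^2_tL^2$ and $\psi\cdot J\xi=0$. By interior parabolic regularity, $\psi$ is continuous and locally in $L^2_tH^1$ for $r>0$ and $t<t_1$.

The director equation has the form $D_tX=D_r^2X+r^{-1}D_rX+SX$, where $S$ is of order zero. By rotation invariance, $J\xi$ solves it. Hence
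\[
0=\partial_t(\psi\cdot J\xi)=\frac1r\partial_r\big[r\big(\psi\cdot D_r(J\xi)-D_r\psi\cdot J\xi\big)\big]=-\frac2r\,\partial_r\big(r\,v_3\,\psi\cdot Jv_r\big).
\]
The function $r\,v_3\,\psi\cdot Jv_r$ is thus independent of $r$. It is also in $L^1(dr)$, so it vanishes. Where $j\ne0$, the vectors $J\xi$ and $Jv_r$ are linearly independent. So $\psi=0$ wherever $v_3j\ne0$. It follows that $\psi\equiv0$, and the functional is zero.

\emph{Step 2: the remaining forces.} Suppose that $T^*<\infty$ and that $v_3j$ vanishes on a rectangle. The functions $v_3$ and $w$ solve linear parabolic equations with constant diffusivity and locally bounded coefficients in $r>0$. By spatial unique continuation \cite{SS}, if one of them vanishes on an open set, then it vanishes for all $r$ at some time. This is impossible for $v_3$, since $v_3(0,t)=\pm1$. For $w$ it would make $d$ constant from that time on, and then $T^*=\infty$.

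Hence there is a rectangle with rational vertices on which $j=0$ and $\xi\ne0$. On it, $v_r$ and $\tau$ are parallel to $\xi$, by \eqref{stat}. So \eqref{jt} gives $\Om_r=0$. The fluid equation then shows that $f/(\varrho r)=\Om_t$ is independent of $r$ on this rectangle. Such forces lie in a countable union of proper closed subspaces of $L^2$, which is meager. This proves Theorem \ref{stir}. \qed

\end{document}
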